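\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ts}{\tilde\sigma}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
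\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\re}{Re}

\title{Galois Action on Stokes Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the \'etale realization of Stokes local systems in characteristic zero. An extension of $\Aut(\C)$ by $\widehat\Z(1)$ conjugates Stokes local systems with torsion or $\ell$-adic coefficients, on smooth varieties of any dimension and for all good irregular types, ramified or not. The kernel acts by rotating the irregular type. The construction rests on an irregular version of the Riemann existence theorem. It gives a Galois action on the $\ell$-adic points of the Betti moduli spaces of filtered Stokes $G$-local systems, and the action on Stokes data is faithful already on the affine line. As an application over $\C$, we prove in every dimension that Stokes local systems with quasi-unipotent formal and topological monodromies are Zariski dense in their moduli.
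\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Wild nonabelian Hodge theory compares three kinds of objects: meromorphic Higgs bundles, meromorphic connections and Stokes local systems \cite{BB04,Moc11}. The last ones form the Betti side. They were introduced by Deligne and Malgrange on curves \cite{DMR07}, and by Mochizuki and Sabbah in higher dimensions \cite{Moc11,Sab13}. Their moduli are the wild character varieties of Boalch and Boalch--Yamakawa \cite{Boa14,BY15}, the Betti moduli spaces of filtered Stokes $G$-local systems of Huang--Sun \cite{HS24}, and, in any dimension, the stacks of Porta--Teyssier \cite{PT25}.

For regular singularities there is a fourth side. By the Riemann existence theorem, a local system with finite coefficients is an \'etale sheaf, so it can be conjugated by any automorphism of $\C$. The resulting Galois action on the $\ell$-adic points of character varieties is the starting point of the arithmetic study of local systems. It also has consequences over $\C$, such as the density theorem of Esnault--Kerz \cite{EK23}. To our knowledge, no such action has been constructed for Stokes local systems, although the analogy with wild ramification has guided the subject since \cite{DMR07}. The difficulty is visible in the definition. A Stokes filtration depends on inequalities $\re q<\re q'$ along real directions, and automorphisms of $\C$ do not respect these. Moreover, the affine line carries many Stokes local systems, while its \'etale fundamental group is trivial.

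The closest earlier results concern Stokes structures of exponential type, whose exponents are linear functions. The Laplace transform identifies them with constructible sheaves on $\A^1$ with vanishing cohomology \cite{Mal91,KKP08,DHMS20,YZ24}, and identifies the tensor product with additive convolution \cite{KS11,FJ,KS25}. Such sheaves, and their families \cite{Vir26}, are algebraic. But a general Stokes local system is not given as a Laplace transform. In this paper we show that, with finite coefficients, it is locally a direct summand of one, and we use this to construct the Galois action in general.

\subsection{Main result}
Fix a prime $\ell$. A \emph{coefficient ring} is an Artinian local ring $\Lambda$ with residue field $\Fl$. Complete Noetherian local rings with this residue field, such as $W(\Fl)$, are covered by passing to the limit. Let $X$ be a smooth complex variety with a simple normal crossing divisor $D$, and let $\St(X,D;\Lambda)$ be the category of good Stokes local systems on $(X,D)$ (Definition \ref{defn_St}). On a curve every Stokes local system is good. For $\sigma\in\Aut(\C)$, we write $\sigma X$ for the conjugate variety and $\sigma F$ for the conjugate of an \'etale sheaf $F$.

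In \S\ref{sect_RET} we attach a Stokes local system $\Lap F$ to suitable algebraic constructible sheaves $F$ on $(X\setminus D)\times\A^1$, and we prove an irregular Riemann existence theorem.

\begin{thm}[Theorem \ref{thm_RET}]
Every object of $\St(X,D;\Lambda)$ is, \'etale locally on $X$, a direct summand of some $\Lap F$.
\end{thm}

In \S\ref{sect_Galois} we show that the morphisms between the objects $\Lap F$ are algebraic as well, once the Galois action on their underlying local systems is corrected by a gamma factor. This gives the main theorem.

\begin{thm}[Theorem \ref{thm_main} and Proposition \ref{prop_formal}]\label{thm_intro}
There is a group extension
\[
1\longrightarrow\widehat\Z(1)\longrightarrow\cG\longrightarrow\Aut(\C)\longrightarrow1,
\]
pulled back from a profinite extension $\cG_\Q$ of $\Gal(\overline\Q/\Q)$, such that every $\ts\in\cG$ over $\sigma$ defines equivalences
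\[
\ts:\St(X,D;\Lambda)\xrightarrow{\ \sim\ }\St(\sigma X,\sigma D;\Lambda).
\]
They are compatible with composition in $\cG$, tensor products, pullbacks, change of $\Lambda$ and Laplace transforms. They induce the usual conjugation by $\sigma$ on underlying local systems, on exponents and, on curves, on formal local systems. On curves, the generator of $\widehat\Z(1)$ acts by the isomonodromic deformation along the loop $e^{-i\phi}Q$, $0\le\phi\le2\pi$, of irregular types.
\end{thm}

In \S\ref{sect_moduli} we apply this to moduli spaces. Write $\cG_k\subseteq\cG_\Q$ for the inverse image of $\Gal(\overline\Q/k)$.

\begin{thm}[Theorem \ref{thm_G}]
Let $G$ be a connected reductive group, and let $(X,D,\boldsymbol Q)$ be a curve with irregular types, defined over a number field $k$. For all weights $\boldsymbol\theta$, the group $\cG_k$ acts on the isomorphism classes of $\boldsymbol\theta$-filtered Stokes $G$-local systems with irregular type $\boldsymbol Q$ and with torsion or $\ell$-adic coefficients. The action preserves stability, and its orbits are finite for torsion coefficients.
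\end{thm}

The action is also compatible with wild mapping class groups (Corollary \ref{cor_Hurwitz}). The next statement involves only complex geometry. For regular singularities it is the theorem of Esnault--Kerz for ${\rm GL}_n$.

\begin{thm}[Theorem \ref{thm_density}]
Let $X$ be projective, of any dimension. In the moduli stack of complex Stokes local systems with given good exponents, those whose formal and topological monodromies around $D$ are all quasi-unipotent are Zariski dense.
\end{thm}

In \S\ref{sect_eg} we work out three examples.
\begin{enumerate}
\item On the projective line of reducible stable points in the weighted Eguchi--Hanson space of \cite{HS24}, the action is multiplication by a ratio of two gamma values.
\item The group $\cG_\Q$ acts faithfully on the Stokes local systems on the affine line with exponents in $\Z[x]$ (Theorem \ref{thm_faithful}).
\item For odd $\ell$, the extension $\cG_\Q$ has no continuous splitting (Proposition \ref{prop_nonsplit}). Thus the rotations cannot be removed from the construction.
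\end{enumerate}

Several ingredients are known. The lemmas of \S\ref{subsect_sheaves} are classical over fields \cite{Mal91,Moc11,Sab13,Boa14}, and Proposition \ref{prop_Borel} and Lemma \ref{lem_conv} are versions in families of the results on exponential type quoted above. We include proofs because we need them over rings. The gamma factor is essentially Anderson's hyperadelic gamma function \cite{And89}, which factors Ihara's beta function \cite{Iha86}. Deligne observed that convolution has to replace the tensor product in the \'etale Thom--Sebastiani theorem \cite{Ill17}. Our criterion for moderate growth is modelled on the use of bounded translations by D'Agnolo--Kashiwara \cite{DK16}, and the deduction of Theorem \ref{thm_density} from a Galois action follows the idea of \cite{EK23}.

\section{Irregular Riemann Existence Theorem}\label{sect_RET}

We collect two facts on Stokes filtrations in \S\ref{subsect_sheaves} and describe the topological Laplace transform in \S\ref{subsect_Laplace}. Stokes local systems are defined in \S\ref{subsect_St}, and the existence theorem is proved in \S\ref{subsect_RET}.

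Local systems have free stalks of finite rank. Every finitely generated subring of a coefficient ring $\Lambda$ is finite, so the sheaves below are defined over finite rings. We therefore identify \'etale constructible sheaves on a complex variety with analytic sheaves constructible for an algebraic stratification. This identification commutes with direct images and nearby cycles (\cite[XI, XVI]{SGA4}, \cite[XIV]{SGA7}, \cite[\S6.1]{BBD82}). In \S\ref{subsect_sheaves} and \S\ref{subsect_Laplace}, $\Lambda$ may be any Artinian local ring.

\subsection{Stokes Sheaves}\label{subsect_sheaves}
Let $Y$ be a manifold with corners and $\Sigma\to Y$ a finite covering. Suppose that any two distinct local sections $q,q'$ have a continuous angle $\alpha(q,q')\in\R/2\pi\Z$. It will always be the argument of a difference $q-q'$ of functions, or a boundary value of such an argument. We write $q<_yq'$ if $\cos\alpha(q,q')<0$ at $y$. This is a partial order, and it is an open condition on $y$.

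A \emph{Stokes filtration} on a local system $L$ on $Y$ is a family of submodules $L_{\le q,y}\subseteq L_y$ which is locally \emph{split} by a grading $L=\bigoplus_qL_q$, in the sense that $L_{\le q,y}=\bigoplus_{q'\le_yq}L_{q'}$. We then call $L$ a \emph{Stokes sheaf}. A map of local systems is \emph{filtered} if it preserves the filtrations. In split gradings, this means at $y$ that its component $L_q\to L'_{q'}$ vanishes unless $q'\le_yq$. The graded pieces $\gr_qL$ form a local system on $\Sigma$.

\begin{lem}\label{lem_interval}
Let $Y=[a,b]$. Suppose that the orders at $a$ and $b$ are total, and that any two sections are incomparable at no more than one point, where their order is reversed. Then every Stokes sheaf is split by a single grading, and a map which is filtered at $a$ and $b$ is filtered. Hence Stokes filtrations on $L$ correspond to pairs of flags, at $a$ and at $b$, which have a common splitting.
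\end{lem}

\begin{proof}
Let $y$ be a point where the order is not total. Suppose that a grading $E_1$ splits $L$ on $[a,y)$ and that $E_2$ splits $L$ near $y$. Then $E_2=gE_1$, where $g$ is unipotent and triangular for the total order just before $y$. Divide the pairs $q<q'$ of this order into the set $R_1$ of those not yet reversed and the set $R_2$ of those already reversed. Both relations are transitive, so $g=g_1g_2$ with $g_i$ unipotent and supported on $R_i$. The grading $g_1E_1$ still splits $L$ on $[a,y)$. It differs from $E_2$ by an automorphism supported on $R_2$, so it also splits $L$ near $y$. Induction gives the first assertion. The second holds because a pair ordered in the same way at $a$ and $b$ is so ordered everywhere.
\end{proof}

\begin{lem}[Isomonodromy]\label{lem_iso}
Let $Y=S^1\times B$ with $B$ connected, and suppose that every $\alpha(q,q')$ is strictly monotone along the circles.
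\begin{enumerate}
\item Let $L$ be a local system on $Y$. The sets of Stokes filtrations on its restrictions to the circles form a locally constant sheaf on $B$, whose sections are the Stokes filtrations on $L$. These sets are finite if $\Lambda$ is finite.
\item A map between Stokes sheaves on $Y$ which is filtered on one circle is filtered.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $b_0\in B$. Cut the circle over $b_0$, at points where the order is total, into arcs on which every angle varies by less than $\pi$. For $b$ near $b_0$, the orders at the cut points do not change, and Lemma \ref{lem_interval} applies to each arc. So a Stokes filtration over $b$ is a sequence of flags at the cut points such that consecutive flags have a common splitting, and a map is filtered if and only if it preserves these flags. This description does not depend on $b$.
\end{proof}

\subsection{Laplace Transform}\label{subsect_Laplace}
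Let $B$ be a manifold and $\Sigma\subset B\times\C$ a finite covering of $B$. Let $\cE(B,\Sigma)$ be the category of sheaves $F$ on $B\times\C$ with finite free stalks which are locally constant on $\Sigma$ and on its complement, and satisfy $R\Gamma(\C,F_b)=0$ for all $b$. The coordinate on $\C$ is $t$. The stalks at $t=Re^{i\phi}$, $R\gg0$, form a local system $\omega^\phi F$ on $B$. Put $\omega=\omega^0$, and let $T$ be the monodromy of $\omega F$ as $\phi$ goes from $0$ to $2\pi$. For $c\in\R$, set
\[
\Fil^\phi_cF_b=\Gamma(\{\re(e^{-i\phi}t)>c\},F_b),\qquad \Fil_c=\Fil^0_c.
\]

Choose $\psi$ such that $e^{i\psi}$ is parallel to no difference of two points of $\Sigma_b$, and put $V=(\omega^\psi F)_b$. The rays $q+\R_{\ge0}e^{i\psi}$ give maps from the stalks $F_q$ to $V$, and $R\Gamma(\C,F_b)$ is the complex $V\oplus\bigoplus_qF_q\to\bigoplus_qV$. It is acyclic if and only if each $F_q\to V$ is injective and $V\to\bigoplus_qV/F_q$ is bijective. Thus $V=\bigoplus_q\Phi_q$ with $F_q=\bigoplus_{q'\ne q}\Phi_{q'}$. If $|\phi-\psi|\le\pi/2$, the half-plane $\re(e^{-i\phi}t)>c$ contains the ray from each of its points. Therefore
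\begin{equation}\label{eq_split}
\Fil^\phi_cF_b=\bigoplus_{\re(e^{-i\phi}q)\le c}\Phi_q\qquad(|\phi-\psi|\le\pi/2).
\end{equation}

Equip $B\times S^1$ with the angles $\arg(q-q')-\phi$. The local systems $\omega^\phi F$ form a local system $\widehat F$ on it. Let $\widehat F_{\le q,y}$ consist of the elements which lie in $\Fil^\phi_{\re(e^{-i\phi}q)}F_b$ for all $(b,\phi)$ near $y$. By \eqref{eq_split}, $\widehat F$ is a Stokes sheaf, and any grading which splits it also splits $\Fil^\phi$.

\begin{prop}\label{prop_Borel}
The functor $F\mapsto\widehat F$ is an equivalence between $\cE(B,\Sigma)$ and the category of Stokes sheaves on $B\times S^1$.
\end{prop}

\begin{proof}
Both categories are locally constant over $B$, the second by Lemma \ref{lem_iso}. So we may assume that $B$ is a point and, after a rotation, that $\re q_1<\dots<\re q_n$. Take $\psi=\pi/2$. Apply Lemma \ref{lem_interval} to $[0,\pi]$ and $[-\pi,0]$. It shows that a Stokes sheaf is the same as a graded module $V=\bigoplus\Phi_i$ with an automorphism $T$ such that
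\[
T^{-1}V_{\le i}\oplus V_{>i}=V\quad\text{for all }i,
\]
where $V_{\le i}=\bigoplus_{j\le i}\Phi_j$ and $V_{>i}=\bigoplus_{j>i}\Phi_j$. Morphisms are graded maps commuting with $T$.

On the other side, $F$ is given by the graded module $V$ and the clockwise monodromies $P_i$ around $q_1,\dots,q_i$, with $P_0=1$. The only condition is that $P_{i-1}^{-1}P_i$ is the identity on $\Phi_j$ for $j\ne i$. Since $P_n=T^{-1}$, this says that $P_i=T^{-1}$ on $V_{\le i}$ and $P_i=1$ on $V_{>i}$. These maps $P_i$ are invertible exactly when the displayed condition holds.
\end{proof}

\begin{defn}
An \emph{exponential sheaf} on a complex variety $S$ is a constructible sheaf $F$ on $S\times\A^1$ with free stalks, which is locally constant outside a closed subvariety finite over $S$, and satisfies $R\Gamma(\C,F_s)=0$ for all $s\in S(\C)$. These sheaves form a category $\cE(S)$.
\end{defn}

The objects $\omega F$, $T$ and $\Fil$ are defined as above, and $T$ has finite order when $\Lambda$ is a coefficient ring. The definition is algebraic, so $\sigma$ maps $\cE(S)$ to $\cE(\sigma S)$.

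\subsection{Stokes Local Systems}\label{subsect_St}
Let $U=X\setminus D$, and let $\varpi:\widetilde X\to X$ be the real oriented blow-up along the components of $D$. Local systems on $U$ extend uniquely to $\widetilde X$. Near $x\in X$, take \'etale coordinates with $D=\{z_1\cdots z_m=0\}$. An \emph{exponent} at $p\in\varpi^{-1}(x)$ is a branch near $p$ of an algebraic function which is meromorphic in $z_1^{1/r},\dots,z_m^{1/r},z_{m+1},\dots$ for some $r$, with poles along $D$. We write $q\le_pq'$ if $\re(q-q')$ is bounded above near $p$. A finite set $\Sigma$ of exponents is \emph{good} at $x$ if it is stable under monodromy and the difference of any two distinct elements is $z^{-a}$ times a unit, with $a\in\Q_{\ge0}^m\setminus\{0\}$.

\begin{defn}\label{defn_St}
A \emph{Stokes local system} on $(X,D)$ is a local system $L$ on $U$ with submodules $L_{\le q,p}\subseteq L_p$, for all $p\in\widetilde X$ and all exponents $q$ at $p$, such that every point of $\widetilde X$ has a neighbourhood with a finite grading $L=\bigoplus_{q\in\Sigma}L_q$ satisfying $L_{\le q',p}=\bigoplus_{q\le_pq'}L_q$. It is \emph{good} if, for each $x$, one good set $\Sigma$ serves at all points over $x$. Morphisms are filtered maps.
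\end{defn}

This includes the good Stokes structures of \cite{Moc11,Sab13,PT25} with algebraic exponents. Tensor products, duals and pullbacks along morphisms of pairs are defined by means of the local gradings. A \emph{curve germ} in $X$ is a pointed smooth algebraic curve $(C,y)$ with a morphism $C\to X$ sending $C\setminus\{y\}$ into $U$.

\begin{lem}\label{lem_test}
\begin{enumerate}
\item The image of a filtered idempotent of a good Stokes local system is a good Stokes local system.
\item A map between the local systems underlying two Stokes local systems is filtered if its pullback to every curve germ is filtered.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a local grading the idempotent $e$ is triangular. Let $e_0$ be its diagonal part. Then $g=ee_0+(1-e)(1-e_0)$ is unipotent and triangular, and $e=ge_0g^{-1}$. So $e$ is diagonal in another split grading.

(2) Suppose that a component $L_q\to L'_{q'}$ near $p$ is nonzero, although $\re(q'-q)$ is not bounded above near $p$. By the Nash curve selection lemma \cite[Proposition 8.1.13]{BCR98}, $\re(q'-q)$ tends to $+\infty$ along a real arc which ends at $p$ and is given by algebraic power series. The complexification of this arc is a curve germ on which the map is not filtered.
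\end{proof}

We call $F\in\cE(U)$ \emph{adapted} if near each point of $D$ it belongs to $\cE(\,\cdot\,,\Sigma)$, for a set $\Sigma$ of exponents whose differences are of the form $z^a$ times a unit, with $a\le0$ or $a\ge0$. On a curve every $F$ is adapted. For adapted $F$, let $\Lap F$ be the local system $\omega F$ with the submodules
\[
(\Lap F)_{\le q,p}=\{v\mid \text{there is $C$ with } v\in\Fil_{\re q(w)+C}F_w\text{ for all $w\in U$ near }p\}.
\]
The arguments of the differences extend continuously to $\widetilde X$. Hence a single direction $\psi\in(-\pi/2,\pi/2)$ works in \eqref{eq_split} for all $w$ near $p$, and the $\Phi_q$ split $\Lap F$ there. So $\Lap F$ is a Stokes local system. It is good, since averaging $\Sigma$ over each class modulo bounded functions gives a good set. The same gradings show that $\Lap$ commutes with pullback to curve germs.

\subsection{The Existence Theorem}\label{subsect_RET}

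\begin{lem}\label{lem_alg}
Let $\Sigma\subset U\times\A^1$ be finite \'etale over $U$, let $V$ be a local system on $U$, and let $W$ be a small polydisc around $x\in X$. Let $F\in\cE(W\setminus D,\Sigma)$ satisfy $\omega F=V|_{W\setminus D}$. Then there is an \'etale neighbourhood $(X',D')$ of $x$ such that $F$ extends to an object $F'\in\cE(X'\setminus D',\Sigma)$ with $\omega F'=V$.
\end{lem}

\begin{proof}
We may replace $\Lambda$ by a finite subring. For $w\in U$, consider the objects $H\in\cE(\{w\},\Sigma_w)$ equipped with an isomorphism $\omega H\cong V_w$. They have no nontrivial automorphisms, and there are finitely many of them. So they form a finite covering $Y\to U$, which carries a tautological sheaf. By the classical Riemann existence theorem, $Y$ is algebraic. The sheaf $F$ is a section of $Y$ over $W\setminus D$. This section extends to the normalization of $X$ in $Y$, which is \'etale over $X$ along its image. Let $X'$ be the \'etale locus.
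\end{proof}

\begin{thm}[Irregular Riemann Existence Theorem]\label{thm_RET}
Let $L\in\St(X,D;\Lambda)$ and $x\in X$. There are an \'etale neighbourhood $(X',D')$ of $x$, an adapted exponential sheaf $F$ on $X'\setminus D'$, and morphisms
\[
L|_{X'}\xrightarrow{\ i\ }\Lap F\xrightarrow{\ \pi\ }L|_{X'},\qquad \pi i=1.
\]
The singular locus of $F$ can be taken inside any good set $\Sigma$ indexing $L$ at $x$.
\end{thm}

We call $(X',F,i,\pi)$ a \emph{presentation} of $L$.

\begin{proof}
If $x\notin D$, take $F=L\boxtimes j_!\Lambda$, where $j:\mathbb G_m\hookrightarrow\A^1$. Suppose that $x\in D$. After passing to an \'etale neighbourhood, we may assume that the elements of $\Sigma$ are defined on a Kummer cover of $U$, and that their differences are monomials times units on the whole Kummer cover of $X$.

\emph{Rotation.} Let $W$ be a small polydisc around $x$ and $\widetilde W=\varpi^{-1}(W)$. Simultaneous rotation of $z_1,\dots,z_m$ writes $\widetilde W$ as $S^1\times B$. Since $\Sigma$ is good, the angles $\arg(q-q')-\phi$ extend continuously to $\widetilde W\times\R_\phi$ and are strictly monotone along these circles. The space $\widetilde W\times\R$ retracts by deformation onto $\varpi^{-1}(x)\times\{0\}$. By Lemma \ref{lem_iso}, the filtration of $L$ over $x$ extends uniquely to a Stokes filtration $(\mathcal F^\phi)_{\phi\in\R}$ on $\widetilde W\times\R$.

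The rule $\mathcal F^0\mapsto\mathcal F^{2\pi}$ is a permutation $\tau$ of the set of Stokes filtrations on $L|_{\varpi^{-1}(x)}$ indexed by $\Sigma$. Our filtration is defined over a finite subring of $\Lambda$, and only finitely many filtrations are defined over this subring. Hence $\mathcal F^{\phi+2\pi N}=\mathcal F^\phi$ for some $N>0$. The Stokes sheaf
\[
\bigoplus_{j\in\Z/N}(L,\mathcal F^{\phi+2\pi j})
\]
therefore descends to $\widetilde W\times\R/2\pi\Z$, by cyclic permutation of the summands. By Proposition \ref{prop_Borel}, its restriction over $W\setminus D$ is $\widehat F$ for some $F\in\cE(W\setminus D,\Sigma)$ with $\omega F=L^{\oplus N}$. By Lemma \ref{lem_alg}, $F$ extends to an adapted exponential sheaf on some $X'\setminus D'$. Let $i$ and $\pi$ be the inclusion and the projection of the summand $j=0$. A grading which splits the above Stokes sheaf near $(p,0)$, for $p$ over $x$, splits $\Fil F_w$ for all $w$ near $p$, and hence splits $\Lap F$. So $i$ and $\pi$ are filtered over $x$, and then over an analytic neighbourhood of $x$.

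\emph{Continuation.} Shrink $X'$ so that every stratum $S$ of $D'$ is connected and has $x$ in its closure. The condition that the exponents of $L$ at $y\in S$ lie in $\Sigma$ modulo bounded functions is open and closed in $y$, by the identity principle. It holds near $x$, hence on all of $S$. Now apply Lemma \ref{lem_iso}(2) to $\varpi^{-1}(S)$, with the set $\Sigma$ modulo functions bounded along $S$. It shows that $i$ and $\pi$ are filtered over $S$.
\end{proof}

On a curve, $\tau$ does not depend on the choice of $\Sigma$. Applying it at every pole gives an autoequivalence of $\St(X,D;\Lambda)$, which we call the \emph{rotation}.

\section{Galois Conjugation of Stokes Local Systems}\label{sect_Galois}

We would like to conjugate a Stokes local system by conjugating its presentations. The obvious isomorphism $\sigma(\omega F)\cong\omega(\sigma F)$ does not respect convolution, and it has to be corrected. We study convolution in \S\ref{subsect_conv} and define $\cG$ as the group of all corrections in \S\ref{subsect_group}. The main theorem is proved in \S\ref{subsect_main}, and formal local systems are treated in \S\ref{subsect_formal}.

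\subsection{Convolution}\label{subsect_conv}
For $F,H\in\cE(S)$, put $F*H=R^1{\rm sum}_*(F\boxtimes_SH)$, where ${\rm sum}:S\times\A^2\to S\times\A^1$ is the addition. This operation commutes with $\sigma$.

\begin{lem}\label{lem_conv}
The other direct images vanish, $F*H$ belongs to $\cE(S)$, and its formation commutes with change of $S$ and of $\Lambda$. There is a natural isomorphism
\[
\omega F\otimes\omega H\cong\omega(F*H),
\]
compatible with base change, with $T$, with the filtrations $\Fil^\phi$, and with the associativity and commutativity constraints of $(F*H)[1]=R{\rm sum}_*(F[1]\boxtimes H[1])$. In particular, $\Lap(F*H)=\Lap F\otimes\Lap H$ on a curve.
\end{lem}

\begin{proof}
Locally in $(s,u)\in S\times\A^1$, the singular points of $F_s(t)\otimes H_s(u-t)$ stay in a fixed compact disc of the $t$-plane. So the direct image commutes with base change, and its stalk is $R\Gamma(\C,F_s\otimes H_s(u-\cdot))$. This complex has no $H^2$. For $u\gg0$, the half-planes $\re t>u/2-1$ and $\re t<u/2+1$ are acyclic. Indeed, on each of them one factor is constant and the other has all its singular points there. The Mayer--Vietoris sequence gives $H^0=0$ and $H^1\cong\omega F\otimes\omega H$.

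For fixed $s$, the sheaf $R^0{\rm sum}_*$ is thus generically zero. It has no sections with finite support, because the stalks of $F_s$ and $H_s$ are direct summands of the nearby stalks. So it vanishes. The same holds over the residue field, and hence $F*H$ has free stalks and commutes with change of $\Lambda$. Its fibres are acyclic by the K\"unneth formula.

Let $Z,Z'$ be the singular loci of $F,H$. We check that $F*H$ is locally constant outside $Z+Z'$. Choose small disjoint closed discs $\Delta_q$ around the points of $Z_s$. For $s'$ near $s$, the cohomology of $F_{s'}$ relative to $\bigcup\Delta_q$ is locally constant, and its total cohomology vanishes. So each $R\Gamma(\Delta_q,F_{s'})$ is locally constant. If $u\notin Z_s+Z'_s$, we can take the discs around $Z_s$ and around $u-Z'_s$ to be disjoint, and then one factor is constant on each disc. The same exact triangle shows that $F*H$ is locally constant near $(s,u)$.

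If $a\in\Fil_cF_s$, $b\in\Fil_{c'}H_s$ and $\re u>c+c'$, then
\begin{equation}\label{eq_cocycle}
a(t)\otimes b(u-t),\qquad c<\re t<\re u-c',
\end{equation}
is a \v Cech cocycle for the covering by $\re t>c$ and $\re t<\re u-c'$. So $\Fil_c\otimes\Fil_{c'}$ maps into $\Fil_{c+c'}$. Let $d_q$ and $d'_{q'}$ be the drops of the ranks of $F_s$ and $H_s$. An Euler characteristic count shows that the rank of $(F*H)_s$ drops by $\sum_{q+q'=u}d_qd'_{q'}$ at $u$. The two filtrations therefore have the same ranks, and they coincide.

Finally, $\Fil_cF_s=H^0_{\{\re t\le c\}}(\C,F_s[1])$. After fixing a universal sign, our map is the cross product in cohomology with supports, so it is associative and commutative. It can be formed in every direction $\phi$, so it commutes with $T$.
\end{proof}

\subsection{The Group $\cG$}\label{subsect_group}
Let $F\in\cE(S)$ with $T^N=1$. The pullback of $F$ by $t=\eta^{-N}$ extends to a local system near $S\times\{\eta=0\}$, whose restriction to $\eta=0$ is $\omega F$. This description is algebraic, so it gives a natural isomorphism
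\[
\can_\sigma:\sigma(\omega F)\longrightarrow\omega(\sigma F).
\]

An exponential sheaf on a point is \emph{monodromic} if it is locally constant outside $t=0$. Such a sheaf is the extension by zero of a local system on $\mathbb G_m$. By Lemma \ref{lem_conv}, $\omega$ is a tensor equivalence between monodromic sheaves and continuous representations of $\widehat\Z(1)=\pi_1^{\text{\rm \'et}}(\mathbb G_m)$ on finite free modules. Let $A_N$ be the monodromic sheaf such that $\omega A_N$ is the algebra of functions on $\Z/N$. It has a basis $e_j$ with $Te_j=e_{j+1}$.

\begin{defn}
The group $\cG$ consists of the pairs $\ts=(\sigma,\gamma)$, where $\sigma\in\Aut(\C)$ and $\gamma_M:\omega M\to\omega(\sigma M)$ is a natural isomorphism on monodromic sheaves over $\Fl$ which is \emph{multiplicative}, that is, $\gamma_{M*M'}=\gamma_M\otimes\gamma_{M'}$. The group law is composition.
\end{defn}

Every natural isomorphism has the form $\gamma=\Gamma_{\ts}(T)\circ\can_\sigma$, with $\Gamma_{\ts}$ a unit of $\varprojlim_N\Fl[T]/(T^N-1)$. For a subfield $k\subset\C$, let $\cG(k,N)$ be the subgroup on which $\sigma|_k=1$ and $\Gamma_{\ts}\equiv1$ modulo $T^N-1$.

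\begin{lem}\label{lem_group}
\begin{enumerate}
\item The map $\cG\to\Aut(\C)$ is onto, with kernel $\widehat\Z(1)$ topologically generated by $(1,T)$. Each $\gamma$ lifts uniquely to a multiplicative isomorphism over every coefficient ring $\Lambda$, and $\Gamma_{\ts}(1)=1$.
\item Given $N$ and $\Lambda$, there is a number field $k_0$ with the following property. For every $k\supseteq k_0$, the group $\cG(k,N)$ maps onto $\Aut(\C/k)$ and has index $N$ in its inverse image, and its elements satisfy $\Gamma_{\ts}\equiv1$ modulo $T^N-1$ over $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Both $\omega$ and $\omega\circ\sigma$ are symmetric tensor functors on the representations of $\Z/N$. Since $A_N*A_N\cong\prod_{\Z/N}A_N$ as algebras, $\omega(\sigma A_N)$ is a Galois algebra over $\Lambda$ with group $\Z/N$. As usual in Tannakian duality, the isomorphisms $A_N*M\cong A_N\otimes_\Lambda\omega M$ identify the multiplicative isomorphisms between the two functors with the homomorphisms $\omega(\sigma A_N)\to\Lambda$. The ring $\Lambda$ is strictly henselian, so there are exactly $N$ of these, and they are determined by their reductions. Now pass to the limit over $N$.

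For the unit object $\mathbf 1=j_!\Lambda$, the stalk of $\mathbf 1*\mathbf 1$ at $1$ is $H^1(\A^1,\{0,1\};\Lambda)$, with trivial Galois action. Thus $\Gamma_{\ts}(1)^2=\Gamma_{\ts}(1)$.

(2) The sheaves $A_N$ and $A_N*A_N$ are defined over $\Q$. Choose $k_0$ so that $\Aut(\C/k_0)$ acts trivially on their stalks at $1$. For such $\sigma$, the map $\can_\sigma$ is multiplicative on $A_N$, and hence on all representations of $\Z/N$. So it is one of the $N$ isomorphisms found in (1).
\end{proof}

Monodromic sheaves are defined over $\overline\Q$. So $\cG$ is pulled back from an extension $\cG_\Q$ of $\Gal(\overline\Q/\Q)$, and the subgroups $\cG(k,N)$, for number fields $k$, make $\cG_\Q$ profinite. For every exponential sheaf $F$ over $\Lambda$, we now put
\[
\gamma_F=\Gamma_{\ts}(T)\circ\can_\sigma:\ \sigma(\omega F)\longrightarrow\omega(\sigma F).
\]
This isomorphism is natural in $F$ and commutes with base change.

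We need one more construction. Let $F$ be an exponential sheaf on a point, with singular set $\Sigma$ and $T^N=1$. Pull it back to $\mathbb G_m\times\A^1$ by $(\eta,t)\mapsto t/\eta^N$. The pullback extends as a local system across $\{\eta=0,\,t\ne0\}$. Extend it by zero at the origin. The result is an object
\begin{equation}\label{eq_family}
F^{[N]}\in\cE(\A^1),
\end{equation}
locally constant outside the curves $t=\eta^Nq$, $q\in\Sigma\cup\{0\}$. Its fibre at $\eta=1$ is $F$, and its fibre at $\eta=0$ is monodromic.

\begin{prop}\label{prop_mult}
We have $\gamma_{F*H}=\gamma_F\otimes\gamma_H$ for all $F,H\in\cE(S)$. The isomorphisms $\gamma_F$ are compatible with composition in $\cG$.
\end{prop}

\begin{proof}
By base change we may assume that $S$ is a point. For the families $F^{[N]}$ and $H^{[N]}$, the two sides are morphisms of local systems on the connected variety $\A^1$. They agree at $0$ by the definition of $\cG$, and so they agree at $1$. The same argument applies to composition.
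\end{proof}

\subsection{Conjugation}\label{subsect_main}
In the next two statements $X$ is a curve, $x\in D$, and $\Delta^*$ is a small punctured disc around $x$. A section of a local system over $\Delta^*$ is an element of the stalk at $x$ of its direct image on $X$, so it can be conjugated by $\sigma$. A section of $\omega H$ over $\Delta^*$ is \emph{moderate} if it lies in $(\Lap H)_{\le0,p}$ for all $p$ over $x$.

\begin{lem}\label{lem_moderate}
Let $H\in\cE(U)$. If $s$ is a moderate section of $\omega H$, then $\gamma_H(\sigma s)$ is a moderate section of $\omega(\sigma H)$.
\end{lem}

\begin{proof}
Replace $t$ by $e^{-i\phi}t$ in the definition of $\Lap H$. By \eqref{eq_split}, this gives a Stokes sheaf on $\varpi^{-1}(x)\times\R_\phi$, indexed by the singular points of $H$ modulo bounded functions. By Lemma \ref{lem_iso}(2), $s$ is moderate for every $\phi$. In particular, all $T^js$ are moderate.

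Suppose first that $Ts=s$, so that $s$ is a section of $H$ near $t=\infty$. By compactness of the torus of directions, there are $C,\epsilon>0$ such that $s$ extends to all the half-planes $\re(e^{-i\phi}t)>C$ for $0<|z|<\epsilon$. These extensions are unique, so they glue to a section of $H$ on
\[
\{0<|z|<\epsilon,\ |t|>C\}.
\]
Conversely, a section on such a set is moderate. Thus $s$ is moderate if and only if it comes from the stalk at $(x,\infty)$ of the direct image of $H$ under $U\times\A^1\hookrightarrow X\times\PP^1$. This condition is algebraic, so it holds for $\can_\sigma(\sigma s)$. This section equals $\gamma_H(\sigma s)$, because $\Gamma_{\ts}(1)=1$.

In general, let $T^N=1$ on $\omega H$. The section $\sum_je_j\otimes T^js$ of $\omega(A_N*H)$ is moderate and fixed by $T$. By the first case and Proposition \ref{prop_mult}, the section
\[
\sum_j\gamma_{A_N}(e_j)\otimes\gamma_H(\sigma T^js)
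\]
of $\omega(\sigma A_N)\otimes\Lap(\sigma H)$ is moderate. The $\gamma_{A_N}(e_j)$ form a basis of the first factor, whose only exponent is zero. So the coefficient $\gamma_H(\sigma s)$ is moderate.
\end{proof}

For a map of local systems $f:\omega F\to\omega F'$, put $\ts(f)=\gamma_{F'}\circ\sigma(f)\circ\gamma_F^{-1}$.

\begin{prop}\label{prop_key}
If $f:\Lap F\to\Lap F'$ is filtered over $x$, then $\ts(f):\Lap\sigma F\to\Lap\sigma F'$ is filtered over $\sigma x$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the singular locus of $F$ near $x$. Apply Proposition \ref{prop_Borel} and Lemma \ref{lem_alg} to the dual of $\widehat F$. On an \'etale neighbourhood of $x$, we obtain an exponential sheaf $F^\vee$ with singular locus $-\Sigma$ and $\Lap F^\vee=(\Lap F)^\vee$. The identity of $\Lap F$ and the map $f$ are moderate sections of $\omega(F^\vee*F)$ and $\omega(F^\vee*F')$. By Lemma \ref{lem_moderate}, their conjugates are moderate.

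By Proposition \ref{prop_mult}, the first conjugate is the isomorphism of local systems
\[
\iota=\gamma_{F^\vee}\circ{}^t\gamma_F:(\Lap\sigma F)^\vee\longrightarrow\Lap\sigma F^\vee .
\]
So $\iota$ is filtered. Both sides have the same exponents with the same multiplicities, since these are read off from the ranks of the stalks of $F$. Hence $\iota^{-1}$ is filtered too. Applying $\iota^{-1}\otimes1$ to the second conjugate gives a moderate section of $(\Lap\sigma F)^\vee\otimes\Lap\sigma F'$, and this section is $\ts(f)$.
\end{proof}

We return to pairs $(X,D)$ of any dimension.

\begin{thm}\label{thm_main}
For each $\ts\in\cG$ there is a unique family of functors $\ts:\St(X,D;\Lambda)\to\St(\sigma X,\sigma D;\Lambda)$ with the following properties.
\begin{enumerate}
\item On underlying local systems and their maps, $\ts$ is the conjugation $\sigma$.
\item It commutes with pullbacks, whenever these are good.
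\item For adapted $F$, the map $\gamma_F$ is an isomorphism $\ts\Lap F\cong\Lap\sigma F$.
\end{enumerate}
Moreover, the following hold.
\begin{enumerate}
\item[(4)] The functors are compatible with composition in $\cG$, and so are equivalences. They commute with change of $\Lambda$, and with tensor products whenever these are good.
\item[(5)] On a curve, $(1,T)$ acts by the rotation $\tau$.
\item[(6)] For each $L$ there are a finitely generated field $k$ and an integer $N$ such that $\ts L\cong L$ for all $\ts\in\cG(k,N)$. If $X$, $D$ and the exponents are defined over $\overline\Q$, then $k$ can be taken to be a number field.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\Lap$ and $\gamma$ commute with pullback to curve germs, Lemma \ref{lem_test}(2) extends Proposition \ref{prop_key} to filtered maps between Laplace transforms of adapted sheaves in any dimension.

Let $(X',F,i,\pi)$ be a presentation of $L$. The sheaf $\sigma F$ is adapted, and $\ts(i\pi)$ is a filtered idempotent of $\Lap\sigma F$. By Lemma \ref{lem_test}(1), its image is a good Stokes local system. The map $\gamma_F\circ\sigma(i)$ identifies its underlying local system with $\sigma L$. This defines a Stokes structure on $\sigma L$ over $\sigma X'$.

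Let $f:L\to L'$ be a morphism, and let $(X'',F',i',\pi')$ be a presentation of $L'$. The map $i'f\pi$ is filtered on $X'\times_XX''$. Hence $\ts(i'f\pi)$ is filtered, and so is $\sigma f$. For $f=1$, this shows that the Stokes structures defined by two presentations agree. They glue to an object $\ts L$, which is functorial in $L$. Properties (1) and (3) hold by construction.

A presentation of $L$ pulls back to a presentation on any curve germ. This gives (2) for curve germs, and Lemma \ref{lem_test}(2) gives it in general. Uniqueness follows from Theorem \ref{thm_RET}.

In (4), change of $\Lambda$ is immediate, and composition follows from Proposition \ref{prop_mult}. For tensor products, Lemma \ref{lem_test}(2) reduces us to curves. There the convolution of two presentations is a presentation of the tensor product, and we apply Proposition \ref{prop_mult} again.

For (5), the filtration of $\Lap F$ continued to the angle $\phi$ is the one defined by $\Fil^\phi$. Hence $T$ is an isomorphism $\tau\Lap F\cong\Lap F$. Comparing with (3), we see that $\tau$ and $(1,T)$ agree on all $\Lap F$, and so on their summands.

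For (6), cover $X$ by finitely many presentations. These presentations and the local system $L$ descend to a finitely generated field $k$. Choose $N$ with $T^N=1$ on all the sheaves $F$, and enlarge $k$ as in Lemma \ref{lem_group}(2). For $\ts\in\cG(k,N)$ we have $\gamma_F=\can_\sigma$, so the descent isomorphism $\sigma L\cong L$ preserves the Stokes structures. If the data are defined over $\overline\Q$, it suffices to use presentations at $\overline\Q$-points. These are defined over $\overline\Q$, because finite \'etale covers of $\overline\Q$-varieties are.
\end{proof}

\subsection{Formal Local Systems}\label{subsect_formal}
Let $X$ be a curve, and fix a local coordinate $z$ at $x\in D$. We represent exponents by elements of the group $I=\bigcup_rz^{-1/r}\C[z^{-1/r}]$. The \emph{formal local system} $\gr L=\bigoplus_q\gr_qL$ is a local system with finite monodromy on a finite covering $\Sigma$ of the punctured disc. It is therefore an \'etale object, and $\sigma(\gr L)$ is defined.

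\begin{prop}\label{prop_formal}
There are natural graded isomorphisms $\delta_L:\sigma(\gr L)\to\gr(\ts L)$, compatible with tensor products, with change of $\Lambda$ and with composition in $\cG$.
\end{prop}

\begin{proof}
Let $F$ have singular locus $\Sigma\subset I$, and let $q$ be a branch of $\Sigma$. Near $t=q$, divide $F$ by the constant subsheaf $F_q$, and translate $q$ to the origin. The result is the germ of a unique family $M_q(F)$ of monodromic sheaves. This construction commutes with $\sigma$. By \eqref{eq_split}, restriction to the points $q+\epsilon$, for small $\epsilon>0$, identifies $\gr_q\Lap F$ with $\omega M_q(F)$. Put $\delta_F=\bigoplus_q\gamma_{M_q(F)}$. This is natural for morphisms of sheaves, and compatible with change of $\Lambda$ and with composition.

We claim that $\delta_{F*H}=\delta_F\otimes\delta_H$. This can be checked over a point of $U$. After translations, it is enough to treat the projection
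\[
r:\gr_0(F*H)=\bigoplus_q\gr_qF\otimes\gr_{-q}H\longrightarrow\gr_0F\otimes\gr_0H.
\]
Let $M=M_0(F)$ and $M'=M_0(H)$, and let $\Delta$ be a small disc around $0$. For $|u|$ much smaller than its radius, restriction gives
\[
(F*H)_u=H^1(\C,F\otimes H(u-\cdot))\longrightarrow H^1(\Delta,M\otimes M'(u-\cdot))=(M*M')_u.
\]
This is a map of nearby cycles for the function ${\rm sum}$. So it defines a morphism $\rho:M_0(F*H)\to M*M'$ whose formation commutes with $\sigma$. We have $\omega(\rho)=r$. Indeed, after a small rotation we may assume that $\re q\ne0$ for $q\ne0$. For $u=\epsilon$, the cocycle \eqref{eq_cocycle} representing an element of $\gr_qF\otimes\gr_{-q}H$ lives on the strip $\re q<\re t<\re q+\epsilon$. If $q\ne0$, this strip misses $\Delta$. If $q=0$, the cocycle restricts to the product in $M*M'$. The claim now follows from the naturality and multiplicativity of $\gamma$.

Next let $f:\Lap F\to\Lap F'$ be filtered, with $T^N=1$ on both sides. Consider
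\[
\tilde f=\sum_je_j\otimes T^jfT^{-j}:\omega F\longrightarrow\omega(A_N*F').
\]
It commutes with $T$. All nonzero differences in $I$ have a pole, so Lemma \ref{lem_iso}(2), applied as in the proof of Theorem \ref{thm_RET}, shows that $\tilde f$ is a filtered map on $\Delta^*\times S^1$. By the same lemma for the circles of directions $\phi$, it is filtered over a connected punctured \'etale neighbourhood of $x$. By Proposition \ref{prop_Borel}, it comes from a morphism of sheaves $F\to A_N*F'$. So $\delta$ is natural for $\tilde f$. Using the claim and taking the coefficient of $\gamma_{A_N}(e_0)$, we see that $\delta$ is natural for $f$.

Thus $\delta$ passes to direct summands and does not depend on presentations. Theorem \ref{thm_RET} completes the proof.
\end{proof}

In particular, the exponents of $\ts L$ are the conjugates of those of $L$, with the same multiplicities. Restriction to curve germs shows that this holds in every dimension.

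\section{Galois Action on Betti Moduli Spaces}\label{sect_moduli}

We treat filtered Stokes $G$-local systems on curves in \S\ref{subsect_G}, families of curves in \S\ref{subsect_Hurwitz}, and the density theorem in \S\ref{subsect_density}.

\subsection{Filtered Stokes $G$-local Systems}\label{subsect_G}
Let $X$ be a projective curve, and let $G$ be a split connected reductive group over $\Z$, with cocharacter lattice $X_*$ of a maximal torus. For each $x\in D$, fix a local coordinate, an irregular type $Q_x\in X_*\otimes I$ and a weight $\theta_x\in X_*\otimes\Q$. Assume that $X$, the points $x$, the coordinates and the $Q_x$ are defined over a number field $k$. Representations of $G$ are taken on finite free $\Z$-modules.

\begin{defn}
A \emph{$\boldsymbol\theta$-filtered Stokes $G$-local system with irregular type $\boldsymbol Q$} over $\Lambda$ is a $G(\Lambda)$-local system $P$ on $U$, together with Stokes structures on the associated local systems $P(V)$, and filtrations of their formal local systems by graded local subsystems. These data are functorial in $V$ and compatible with tensor products. For each direction $p$ over $x$, we require a trivialization of $P_p$ in which the Stokes filtrations are split by a branch of $Q_x$ and the filtrations of $\gr P(V)$ are those defined by $\theta_x$.
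\end{defn}

Over $\C$, this is the Tannakian form of the Betti objects of \cite{HS24}. See \cite[\S3]{HJ24} for the comparison of Stokes filtrations with Stokes $G$-local systems. Stability and semistability are defined, as in \cite{HS24}, by the signs of the degrees of the reductions of the Stokes $G$-local system to parabolic subgroups. Let $R$ be a complete Noetherian local ring with residue field $\Fl$. An object over $R$ is a compatible system of objects over its Artinian quotients. Denote by $\mathfrak M_{\rm B}(R)$ the set of their isomorphism classes.

\begin{thm}\label{thm_G}
The group $\cG_k$ acts on $\mathfrak M_{\rm B}(R)$, functorially in $R$. The action lifts the usual Galois action on the underlying and the formal $G$-local systems. Its orbits are finite if $R$ is Artinian. If $R$ is $\Fl$ or a discrete valuation ring, it preserves irreducibility, stability and semistability of the geometric generic fibre.
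\end{thm}

\begin{proof}
Let $R=\Lambda$. Equip $\sigma P$ with the Stokes structures $\ts P(V)$, and transport the filtrations by $\delta$. We have to find the required trivializations. By Proposition \ref{prop_formal}, a stalk of $V\mapsto\gr\ts P(V)$ is isomorphic, as a graded and filtered tensor functor, to a stalk of $V\mapsto\gr P(V)$. So it is the functor $V\mapsto V\otimes\Lambda$, graded by a branch of $Q_x$ and filtered by $\theta_x$. It remains to split the Stokes filtrations at $p$ functorially and compatibly with tensor products.

Extend these filtrations to $\varpi^{-1}(x)\times\R_\phi$ by Lemma \ref{lem_iso}. Only countably many exponents occur. Hence there is $\psi\in(-\pi/2,\pi/2)$ such that they are totally ordered at both ends of $\{p\}\times[\psi-\pi/2,\psi+\pi/2]$. The two orders are opposite. By Lemma \ref{lem_interval}, each $\ts P(V)$ has a splitting on this interval, and it is unique, being the intersection of two opposite flags. By uniqueness, these splittings are functorial and compatible with tensor products. This defines $\ts P$.

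The splittings just constructed are homomorphisms from a torus to $G$, and the filtrations are defined by cocharacters. So all the structure on $P$ is determined by its value on one faithful representation $V$. Apply Theorem \ref{thm_main}(6) to $P(V)$. Enlarge the number field so that $P$ and the filtrations descend to it, and enlarge $N$ so that $\delta=\can_\sigma$. We find that $P$ is fixed by some $\cG(k',N)$. Thus the action factors through $\cG_k$, and it has finite orbits by Lemma \ref{lem_group}(2). For general $R$, pass to the limit.

By the Pl\"ucker relations, a parabolic reduction is a collection of rank one Stokes subobjects of the $P(V_\lambda)$, for highest weight representations $V_\lambda$. Its degrees are the sums over $x$ of the weights of the corresponding lines in $\gr P(V_\lambda)$. After a finite extension of $R$, these subobjects come from morphisms over $R$, obtained by intersecting with the lattices $P(V_\lambda)$. The tensor equivalence $\ts$ matches such collections for $P$ and for $\ts P$, and $\delta$ matches their weights.
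\end{proof}

\begin{rem}\label{rem_cyclo}
Let $\chi$ be the cyclotomic character. Conjugation by $\sigma$ raises the class of a local monodromy to the power $u=\chi(\sigma)^{-1}$. Suppose that $k=\Q$ and that $\boldsymbol Q$ is unramified. Then for every $u\in\widehat\Z^\times$ we obtain a bijection between the objects with formal monodromies conjugate to $(h_x)$ and those with formal monodromies conjugate to $(h_x^u)$. In particular, the solvability of the irregular Deligne--Simpson problem for $G$ over $\Fl$ is invariant under this substitution.
\end{rem}

\subsection{Wild Mapping Class Groups}\label{subsect_Hurwitz}
Let $(\mathcal X,\mathcal D)\to B$ be a smooth projective family of pointed curves over a smooth variety, with a section $s$ disjoint from $\mathcal D$. Fix a family of good sets of exponents along $\mathcal D$. This is an admissible family in the sense of \cite{Boa14}. For $b\in B$, let $\mathcal H_b$ be the set of isomorphism classes of rank $n$ Stokes local systems over $\Lambda$ on the fibre, with these exponents and with a framing at $s(b)$. By Lemma \ref{lem_iso}, these sets form a covering $\mathcal H(\mathcal X)\to B$, whose monodromy is the action of the wild mapping class group. Each object is defined over a finite ring, so each component is a finite covering, and hence is algebraic. These components are the wild analogues of Hurwitz spaces.

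\begin{cor}\label{cor_Hurwitz}
The maps $L\mapsto\ts L$ on the fibres form an isomorphism $\sigma\mathcal H(\mathcal X)\cong\mathcal H(\sigma\mathcal X)$ of coverings of $\sigma B$.
\end{cor}

\begin{proof}
For a component $B'$, there is a tautological framed good Stokes local system on $\mathcal X\times_BB'$. Its conjugate defines a map of coverings $\sigma B'\to\mathcal H(\sigma\mathcal X)$. By Theorem \ref{thm_main}(2), this map is $\ts$ on each fibre.
\end{proof}

\subsection{Density of Quasi-unipotent Points}\label{subsect_density}
Let $X$ be projective, of any dimension. Fix a good sheaf $\mathscr I$ of algebraic irregular values in the sense of \cite{PT25}, for example that of an algebraic flat bundle with good formal structure. Porta--Teyssier prove that the Stokes local systems of rank $n$ with exponents in $\mathscr I$ form an Artin stack $\mathfrak M$, locally of finite type over $\Z$ \cite{PT25}. Choose a curve germ transverse to each component of $D$ at a general point. The monodromies of $L$ and of $\gr L$ on these germs are the \emph{topological} and the \emph{formal} monodromies of $L$.

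\begin{thm}\label{thm_density}
The points of $\mathfrak M(\C)$ whose topological and formal monodromies are all quasi-unipotent are Zariski dense in $\mathfrak M_\C$.
\end{thm}

\begin{proof}
The closure of this set is stable under the automorphisms of the coefficient field $\C$. So it suffices to find such a point in each quasi-compact open substack $\mathfrak U\subseteq\mathfrak M$ with $\mathfrak U(\C)\ne\emptyset$. Let $Y\subseteq(\C^*)^e$ be the set of ordered tuples of eigenvalues of all these monodromies, for points of $\mathfrak U(\C)$. It is constructible by Chevalley's theorem. We show that it contains a torsion point.

Let $y\in Y$. It comes from some $L\in\mathfrak U(A)$, where $A\subset\C$ is a finitely generated ring containing the coordinates of $y^{\pm1}$. By \cite{Cas76}, $A$ embeds in $\Z_\ell\subset W=W(\Fl)$ for some $\ell$. Choose an embedding $W\hookrightarrow\C$ extending $A\subset\C$. By Theorem \ref{thm_main}(6), some group $\cG(k,N)$ with $k$ finitely generated fixes $(X,D,\mathscr I)$, the curve germs and the reduction of $L$ modulo $\ell$.

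For $\ts$ in this group, the objects $\ts(L\otimes W/\ell^j)$ form a formal point of $\mathfrak U$, and hence a point of $\mathfrak U(W)$. By Theorem \ref{thm_main}(1) and Proposition \ref{prop_formal}, its tuple of eigenvalues is $y^u$, where $u=\chi(\sigma)^{-1}$. By Lemma \ref{lem_group}(2), $u$ runs through an open subgroup of $\widehat\Z^\times$. The element $y^u$ depends only on the components of $u$ at the primes dividing $\ell(\ell-1)$. Hence there is $M$ such that $y^m\in Y$ for all positive integers $m\equiv1\pmod M$.

The Zariski closure of these points is $yH$, where $H$ is the algebraic group generated by $y^M$. Since $y^M\in H$, torsion points are dense in $yH$. As $y$ was arbitrary, torsion points are dense in $\overline Y$. Finally, $Y$ contains a dense open subset of $\overline Y$.
\end{proof}

\section{Examples}\label{sect_eg}

Throughout this section $\Lambda=\Fl$. In \S\ref{subsect_EH} we compute the action on a space of extensions, in \S\ref{subsect_line} we prove that the action is faithful, and in \S\ref{subsect_nonsplit} we show that $\cG_\Q$ does not split.

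The first two examples live on $(X,D)=(\PP^1,\infty)$, with coordinate $x$ on $\A^1$. The family \eqref{eq_family} gives a Stokes local system $\Lap F^{[N]}$ with exponents $qx^N$, $q\in\Sigma$. On the circle at infinity it is the pullback of $\widehat F$ by the covering $\phi=-N\arg x$. By Theorem \ref{thm_main}(3),
\begin{equation}\label{eq_line}
\ts\Lap F^{[N]}\cong\Lap(\sigma F)^{[N]}.
\end{equation}

\subsection{Weighted Eguchi--Hanson Space}\label{subsect_EH}
Let $E^q$ be the rank one Stokes local system on $\A^1$ with exponent $q$. An extension of $E^0$ by $E^{x^N}$ is the constant local system $\Lambda^2$, with the line $\langle(1,0)\rangle$ on the $N$ arcs where $\re x^N<0$ and with lines $\langle(a_j,1)\rangle$ on the other $N$ arcs. Hence
\[
{\rm Ext}^1(E^0,E^{x^N})=\Lambda^{\Z/N}/\Lambda,
\]
and $\tau$ shifts the index $j$ by one.

Suppose that $\ell\nmid N$, and let $\zeta\ne1$ be an $N$-th root of unity in $\Lambda$. Let $K_\zeta$ be the rank one monodromic sheaf with $T=\zeta$, with its stalk at $1$ trivialized. Let $F_\zeta\subset K_\zeta\oplus\Lambda_{\A^1}$ be the subsheaf of pairs which agree at $t=1$. It is acyclic, it is defined over $\Q(\mu_N)$, and it is an extension of $K_\zeta$ by the constant sheaf on $\A^1\setminus\{1\}$ extended by zero. This extension does not split, because ${\rm Hom}(K_\zeta,\Lambda_{\A^1})=0$. The class $\varepsilon_\zeta\in{\rm Ext}^1(E^0,E^{x^N})$ of $\Lap F_\zeta^{[N]}$ is nonzero, since a splitting could be averaged over $\Z/N$ to give a splitting of $F_\zeta$.

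If $\sigma$ fixes $\mu_N$, the isomorphism \eqref{eq_line} is multiplication by $\Gamma_{\ts}(1)=1$ on the subobject and by $\Gamma_{\ts}(\zeta)$ on the quotient. Therefore
\[
\ts\,\varepsilon_\zeta=\Gamma_{\ts}(\zeta)\,\varepsilon_\zeta .
\]
Taking $\ts=(1,T)$ shows that the $\varepsilon_\zeta$ are eigenvectors of $\tau$ with distinct eigenvalues, so they form a basis.

For $N=3$, twist by $E^{-x^3/2}$. The nonsplit extensions then form the projective line of reducible ${\rm SL}_2$-objects which become stable for a suitable weight, as in \cite[\S4.3]{HS24}. The group $\cG_{\Q(\mu_3)}$ acts on this line by multiplication by $\Gamma_{\ts}(\zeta)/\Gamma_{\ts}(\zeta^{-1})$.

\subsection{The Affine Line}\label{subsect_line}

\begin{thm}\label{thm_faithful}
The group $\cG_\Q$ acts faithfully on the isomorphism classes of objects of $\St(\PP^1,\infty;\Fl)$ with exponents in $\Z[x]$.
\end{thm}

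\begin{proof}
Suppose that $\ts$ acts trivially. Let $V$ be a nonconstant irreducible local system on $\PP^1\setminus\{0,\pm1\}$, and let $j_*V$ be its direct image restricted to $\A^1$. The universal extension
\[
0\longrightarrow j_*V\longrightarrow F_V\longrightarrow H^1(\A^1,j_*V)\otimes\Lambda_{\A^1}\longrightarrow0
\]
is acyclic, and $\sigma F_V=F_{\sigma V}$. We have $(T-1)^2=0$, so $T^\ell=1$. By \eqref{eq_line} with $N=\ell$, the pullbacks of $\widehat F_V$ and $\widehat F_{\sigma V}$ to the $\ell$-fold covering of the circle are isomorphic. The group $\Z/\ell$ acts on the nonzero $\Fl$-vector space of morphisms between them, so it fixes a nonzero one. This gives a nonzero morphism $F_V\to F_{\sigma V}$. It maps $j_*V$ to $j_*\sigma V$, since $V$ has no constant quotient. It is nonzero on $j_*V$, since $H^0(F_{\sigma V})=0$. Hence $V\cong\sigma V$.

Let $\Pi$ be the \'etale fundamental group of $\PP^1\setminus\{0,\pm1\}$. We have shown that $\sigma$ preserves the kernel of every irreducible representation of $\Pi$ over $\Fl$. Let $H$ be an open normal subgroup. Choose a prime $p$ not dividing $\ell\,[\Pi:H]$, and put $H'=H^p[H,H]$. By the Chevalley--Weil formula, $\Pi/H$ acts faithfully on $H/H'$. So $\Pi/H'$ has no nontrivial normal $\ell$-subgroup, and $H'$ is an intersection of such kernels. Thus $\sigma$ preserves $H'$. It also preserves $H$, because $H/H'$ is the unique Sylow $p$-subgroup of $\Pi/H'$. The group $\Gal(\overline\Q/\Q)$ acts faithfully on the open normal subgroups of $\Pi$, that is, on regular dessins \cite{GJ15}. Hence $\sigma=1$, and $\ts=(1,T^a)$ for some $a\in\widehat\Z$.

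Finally, consider the extension in \S\ref{subsect_EH} with $(a_j)=(1,0,\dots,0)$ and $N\ge3$. An isomorphism with a shifted copy preserves the line $\langle(1,0)\rangle$, so it acts on the $a_j$ by an affine map. This forces the shift to be trivial. Hence $N$ divides $a$ for all $N\ge3$, and $a=0$.
\end{proof}

\subsection{The Quadratic Kummer Sheaf}\label{subsect_nonsplit}

\begin{prop}\label{prop_nonsplit}
If $\ell$ is odd, then $\cG_\Q\to\Gal(\overline\Q/\Q)$ has no continuous homomorphic section.
\end{prop}

\begin{proof}
The sheaf $K=K_{-1}$ is defined over $\Q$, so $\ts\mapsto\Gamma_{\ts}(-1)$ is a continuous character of $\cG_\Q$. The stalk of $K*K$ at $1$ is the first cohomology of the affine conic $y^2=t(1-t)$. Its two points at infinity are conjugate over $\Q(i)$. So the Galois group acts on this stalk by $\chi_4\chi_\ell^{-1}$, where $\chi_4$ is the character of $\Q(i)$ and $\chi_\ell$ is the cyclotomic character modulo $\ell$. Multiplicativity gives
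\[
\Gamma_{\ts}(-1)^2=\chi_4(\sigma)\chi_\ell(\sigma)^{-1}.
\]
By the Kronecker--Weber theorem, a section would give a character of $\widehat\Z^\times$ whose square is $\chi_4\chi_\ell^{-1}$. Consider the element of order two which is $-1$ at the prime $2$ and $1$ at all other primes. The square of any character is $1$ on it, whereas $\chi_4\chi_\ell^{-1}$ is $-1$.
\end{proof}

\begin{thebibliography}{DHMS20}

\bibitem[And89]{And89} G. W. Anderson, \emph{The hyperadelic gamma function}, Invent. Math. \textbf{95} (1989).

\bibitem[BB04]{BB04} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004).

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Boa14]{Boa14} P. Boalch, \emph{Geometry and braiding of Stokes data; fission and wild character varieties}, Ann. of Math. \textbf{179} (2014).

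\bibitem[BY15]{BY15} P. Boalch and D. Yamakawa, \emph{Twisted wild character varieties}, arXiv:1512.08091.

\bibitem[Cas76]{Cas76} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[DHMS20]{DHMS20} A. D'Agnolo, M. Hien, G. Morando and C. Sabbah, \emph{Topological computation of some Stokes phenomena on the affine line}, Ann. Inst. Fourier \textbf{70} (2020).

\bibitem[DK16]{DK16} A. D'Agnolo and M. Kashiwara, \emph{Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[DMR07]{DMR07} P. Deligne, B. Malgrange and J.-P. Ramis, \emph{Singularit\'es irr\'eguli\`eres: correspondance et documents}, Soc. Math. France, 2007.

\bibitem[EK23]{EK23} H. Esnault and M. Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. \textbf{257} (2023); arXiv:2101.00487.

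\bibitem[FJ]{FJ} J. Fres\'an and P. Jossen, \emph{Exponential motives}, book manuscript.

\bibitem[GJ15]{GJ15} G. Gonz\'alez-Diez and A. Jaikin-Zapirain, \emph{The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces}, Proc. Lond. Math. Soc. \textbf{111} (2015).

\bibitem[HJ24]{HJ24} A. Hohl and K. Jakob, \emph{Stokes phenomenon of Kloosterman and Airy connections}, arXiv:2404.09582.

\bibitem[HS24]{HS24} P. Huang and H. Sun, \emph{Filtered Stokes $G$-local systems in nonabelian Hodge theory on curves}, arXiv:2404.13553.

\bibitem[Iha86]{Iha86} Y. Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. \textbf{123} (1986).

\bibitem[Ill17]{Ill17} L. Illusie, \emph{Around the Thom--Sebastiani theorem}, with an appendix by W. Zheng, Manuscripta Math. \textbf{152} (2017).

\bibitem[KKP08]{KKP08} L. Katzarkov, M. Kontsevich and T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. \textbf{78} (2008).

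\bibitem[KS11]{KS11} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[KS25]{KS25} M. Kapranov and Y. Soibelman, \emph{Resurgence and perverse sheaves}, arXiv:2512.22718.

\bibitem[Mal91]{Mal91} B. Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Birkh\"auser, 1991.

\bibitem[Moc11]{Moc11} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[PT25]{PT25} M. Porta and J.-B. Teyssier, \emph{The derived moduli of Stokes data}, arXiv:2504.05360.

\bibitem[Sab13]{Sab13} C. Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. \textbf{2060}, Springer, 2013.

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

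\bibitem[SGA7]{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. \textbf{340}, Springer, 1973.

\bibitem[Vir26]{Vir26} R. Virk, \emph{Realizations of exponential sheaves and Fourier transform}, arXiv:2605.14904.

\bibitem[YZ24]{YZ24} T. Y. Yu and S. Zhang, \emph{Topological Laplace transform and decomposition of nc-Hodge structures}, arXiv:2405.19549.

\end{thebibliography}

\end{document}
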